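\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exs}[thm]{Examples}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\F{\mathbb F_2}\def\SS{\mathbb S}
\def\A{\mathcal A}\def\C{\mathcal C}\def\D{\mathcal D}\def\E{\mathcal E}
\def\Q{\mathcal Q}\def\T{\mathcal T}\def\V{\mathcal V}
\DeclareMathOperator{\emb}{emb}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fix}{Fix}\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Si}{Si}

\begin{document}
\title{Euclidean embeddings and the dyadic expansion of the dimension}
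\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every closed smooth $n$-manifold is conjectured to embed in $\R^{2n-\alpha(n)+1}$, where $\alpha(n)$ is the number of ones in the dyadic expansion of $n$. For each value of $\alpha(n)$, we prove the conjecture in infinitely many dimensions. We also show that, for almost all $n$, every closed smooth or PL $n$-manifold embeds in dimension $2n-(\frac23-o(1))\alpha(n)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\emb(n)$ be the least $m$ such that every closed smooth $n$-manifold embeds in $\R^m$, and let $\alpha(n)$ be the number of ones in the dyadic expansion of $n$. Then
\[
2n-\alpha(n)+1\ \le\ \emb(n)\ \le\ 2n .
\]
The upper bound is Whitney's. The lower bound comes from the product of the spaces $\R P^{2^i}$ over the powers $2^i$ in the expansion of $n$, whose normal Stiefel--Whitney class $\bar w_{n-\alpha(n)}$ is nonzero. The \emph{embedding conjecture} asserts that the lower bound is always an equality (see \cite[\S2]{Sk}, \cite{Co2}). It is classical when $\alpha(n)\le 2$.

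Our first result proves it in dimensions with $\alpha(n)$ arbitrarily large.

\begin{bigthm}
Let $j$ be a positive even integer. Let $n=2^b+j$, where $b$ is sufficiently large in terms of $j$. If $j\not\equiv\alpha(j)\pmod 4$, then
\[
\emb(n)=2n-\alpha(n)+1 .
\]
If $j\equiv\alpha(j)\pmod 4$, then $\emb(n)\le 2n-\alpha(n)+2$.
\end{bigthm}

\begin{exs}
(1) For large $b$, one has $\emb(n)=2n-2$ when $n=2^b+12$, and $\emb(n)=2n-3$ when $n=2^b+14$.

(2) For $d\ge1$, the integers $2^{d+1}-2$ and $2^{d+2}-4$ have $d$ ones each and differ modulo $4$. So the conjecture holds for infinitely many $n$ with $\alpha(n)=d+1$.
\end{exs}

\subsection{Almost all dimensions}
The dimensions in Theorem A are sparse. A different method gives two thirds of the conjectured improvement in most dimensions.

Let $\beta(n)$ be the largest integer $k\ge 0$ such that $n\ge 2k^2$ and
\[
\alpha(t)\ge k\qquad\text{whenever } |t-n|\le 2k^2 .
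\]

\begin{bigthm}
Let $M$ be a closed smooth (respectively PL) $n$-manifold. If $d\ge 1$ and $3d+5\le 2\beta(n)$, then $M$ embeds smoothly (respectively piecewise linearly) in $\R^{2n-d}$.
\end{bigthm}

\begin{bigcor}
{\rm(1)} For all $n$ outside a set of density zero,
\[
\tfrac23\alpha(n)-2\log_2\log_2 n-O(1)\ \le\ 2n-\emb(n)\ \le\ \alpha(n)-1 .
\]
{\rm(2)} If $n$ is divisible by a power of two greater than $2\alpha(n)^2$, then $2n-\emb(n)\ge\lfloor(2\alpha(n)-5)/3\rfloor$.
\end{bigcor}

Since $\alpha(n)\sim\frac12\log_2n$ for almost all $n$, this determines the typical order of growth of $2n-\emb(n)$.

\begin{rem}
We do not prove the conjecture for all $n$. The proof of Theorem A gives no bound on $b$. Theorem B says nothing when $n$ is just below a power of two, since $\beta(n)$ is then small.
\end{rem}

\subsection{The filtration of the obstruction}
Let $G$ be the group of order two and $\sigma$ its sign representation. It acts freely on the deleted product $\widetilde M=M\times M-\Delta$, so $m\sigma$ defines a vector bundle over $\widetilde M/G$. Let $O_m$ be the spectrum of sections of the associated fibration with fiber $\Sigma^\infty S^{m\sigma}$. The zero section gives the stable cohomotopy Euler class
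\[
\chi_m\in\pi_0O_m .
\]
In the metastable range, this is the complete obstruction to embedding $M$ in $\R^m$ (see \ref{hw}). Theorem B will be deduced from the following.

\begin{bigthm}
Let $M$ be a closed connected PL $n$-manifold. If $d,r\ge1$ and $d+r\le\beta(n)$, then $\chi_{2n-d}$ has mod $2$ Adams filtration at least $r$.
\end{bigthm}

The case $r=1$ is a form of Massey's relations $\bar w_i=0$ for $i>n-\alpha(n)$ \cite{Ma}. The theorem says that each further digit removes the obstructions of the next order.

\subsection{History}
Work of Haefliger and Hirsch \cite{HH}, together with Massey's relations, gives embeddings in $\R^{2n-1}$ when $n>4$ is not a power of two. Bausum \cite{Ba} and Thomas \cite{Th} found sufficient conditions for embedding in $\R^{2n-2}$. R.~Brown \cite{Br} proved the conjecture up to unoriented cobordism. Building on work of Brown, Gitler and Peterson, Cohen \cite{Co} proved the immersion analogue: \emph{every closed smooth $t$-manifold, $t>1$, immerses in $\R^{2t-\alpha(t)}$.}

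The passage from an immersion to an embedding is the subject of Klein's compression theory \cite{Kl}, which extends results of Levine, Williams and Richter. In the metastable range, what is needed is a desuspension of the normal invariant. In that language, our theorems say that the desuspensions exist for all manifolds of the stated dimensions.

Theorem A uses Cohen's theorem, but only in dimension $j+1$. Its proof combines James periodicity with the Segal conjecture, as in the theory of the root invariant \cite{MR}. The form of the Segal conjecture that we need is derived from the calculation of Adams, Gunawardena and Miller \cite{AGM} and from Lannes's theory \cite{La}. The connection between these two goes back to Lannes and Zarati \cite{LZ}.

Theorems B and D are independent of Cohen's theorem. As in \cite{Ma} and \cite{BG}, the function $\alpha$ enters through the degrees of Steenrod operations on classes of low degree. We handle the higher order obstructions by functor cohomology, using Pirashvili's vanishing lemma in the manner of \cite{FLS}. The fiberwise description of the obstruction follows Klein and Williams \cite{KW}.

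\subsection{Outline}
Section 2 fixes language. In \S3 we reduce Theorem A to the calculation of a Tate spectrum, which is made in \S4. In \S5 we derive Theorem B and Corollary C from Theorem D. Section 6 contains the functor cohomology, and Theorem D is proved in \S\S7--8.

\section{Preliminaries}

We work in $\infty$-categories, so limits, colimits and fibers are homotopy invariant. Homology and cohomology have $\F$ coefficients unless otherwise indicated. Write $\A$ for the Steenrod algebra, $\SS$ for the sphere spectrum, $H$ for $H\F$, and $\bar H$ for the fiber of $\SS\to H$. An element of $\pi_*X$ has \emph{Adams filtration $\ge r$} if it lifts to $\bar H^{\wedge r}\wedge X$. A spectrum is \emph{$c$-connective} if its homotopy vanishes below degree $c$. We often use the inequality $\alpha(s+t)\le\alpha(s)+\alpha(t)$.

\subsection{Spectra with involution}
A \emph{$G$-spectrum} is a functor from $BG$ to spectra. Let $x\in H^1(BG)$ be the generator, and let $a\colon\SS\to S^\sigma$ be the inclusion of the fixed points.

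\begin{lem}\label{twoa}
The composite $\SS\xrightarrow{a}S^\sigma\to H\Z\wedge S^\sigma$ factors equivariantly through $\SS\to H$. In particular, $2a$ lifts to $\tau_{>0}\SS\wedge S^\sigma$.
\end{lem}

\begin{proof}
The $H\Z$-linear extension of the composite is an element of $H^1(G;\Z^{\rm sign})=\Z/2$. It therefore extends over the cofiber of $2\colon H\Z\to H\Z$.
\end{proof}

For a $G$-spectrum $X$ and each $k\in\Z$, there is a fiber sequence
\begin{equation}\label{tate}
(X\wedge S^{k\sigma})^{hG}\to X^{tG}\to\Sigma(X\wedge S^{k\sigma})_{hG}.
\end{equation}
The Tate spectrum $X^{tG}$ is the limit of the right hand terms as $k\to-\infty$ \cite[\S16]{GM}. It is $2$-complete if $X$ is bounded below \cite[I.2.9]{NS}.

\subsection{Fiberwise spectra}
Let $K$ be a space, and let $G$ act on $K^2$ by switching the factors. A \emph{system} on $K$ is a fiberwise spectrum over $K^2_{hG}$. The projection $p\colon K^2_{hG}\to BG$ gives a pullback functor $p^*$ from $G$-spectra to systems, with left adjoint $p_!$ and right adjoint $p_*$.

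Let $\delta\colon K\times BG\to K^2_{hG}$ be the diagonal, and let $\Q_K$ be the cofiber of $\delta_!\SS\to\SS$. Then $p_!\Q_K=\Sigma^\infty K^2/\Delta$. For a system $\E$, let $\Phi\E$ be the fiberwise spectrum $y\mapsto(\E_{(y,y)})^{hG}$ over $K$. Writing $\Gamma$ for the spectrum of sections, we have
\begin{equation}\label{rel}
\map(\Q_K,\E)=\fib\big(\Gamma(K^2_{hG};\E)\to\Gamma(K;\Phi\E)\big).
\end{equation}

Now let $M$ be a closed PL $n$-manifold. Let $\D$ be the inverse of the tangent spherical fibration of $M^2$. It is a system with fibers $S^{-2n}$. Fiberwise Poincar\'e duality (see \cite{Kl2}, \cite[Ch.~18]{MS}) gives a natural equivalence
\begin{equation}\label{pd}
p_*\E\simeq p_!(\D\wedge\E).
\end{equation}
Lefschetz duality for a regular neighborhood of $\Delta$ identifies $p_*\SS\to p_*\Q_M$ with the restriction map of Spanier--Whitehead duals $D(M^2_+)\to D(\widetilde M_+)$. These dualities are natural under homeomorphisms, so they are equivalences of $G$-spectra. Thus
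\begin{equation}\label{Om}
O_m\simeq(p_*\Q_M\wedge S^{m\sigma})^{hG},
\end{equation}
and $\chi_m$ is the class of $\SS\to\Q_M\xrightarrow{a^m}\Q_M\wedge S^{m\sigma}$. In particular $\chi_m=a\chi_{m-1}$.

\subsection{The obstruction}
Components can be embedded separately, so from now on $M$ is connected and $n\ge2$.

\begin{thm}[Haefliger \cite{Ha}, Weber \cite{We}]\label{hw}
If $2m\ge3n+3$ and $\chi_m=0$, then $M$ embeds piecewise linearly in $\R^m$. If $M$ is smooth, it embeds smoothly.
\end{thm}

The cited papers assume that there is an equivariant map $\widetilde M\to S^{m-1}$. In this range such a map exists if and only if $\chi_m=0$, by the fiberwise Freudenthal theorem \cite[Part II, \S4]{CJ}.

\begin{lem}\label{basic}
Let $m=2n-d$ with $1\le d\le n$. Then $O_m$ is a finite $(1-d)$-connective spectrum, and $\chi_m$ is killed by a power of $2$. For any spectrum $X$ we have $X\wedge O_m\simeq(X\wedge p_*\Q_M\wedge S^{m\sigma})^{hG}$.
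\end{lem}

\begin{proof}
The space $\widetilde M/G$ is the interior of a compact connected $2n$-manifold with nonempty boundary. So it is equivalent to a finite complex of dimension $\le2n-1$, which gives the first and last statements. By \ref{twoa}, the class $2^d\chi_m=(2a)^d\chi_{m-d}$ lifts to the $1$-connective spectrum $(\tau_{>0}\SS)^{\wedge d}\wedge O_m$. Hence it is zero.
\end{proof}

\subsection{Towers}
Functors from an $\infty$-category to spectra will be truncated objectwise.

\begin{lem}\label{tower}
Let $X_\ell\to\dots\to X_0=0$ be a tower of such functors, with layers $Z_i=\fib(X_i\to X_{i-1})$, and let $c\in\Z$. There is a map of towers $X_\bullet\to Y_\bullet$ given on layers by $Z_i\to\tau_{\le c+\ell-i}Z_i$. The fiber of $X_\ell\to Y_\ell$ is $(c+1)$-connective.
\end{lem}

\begin{proof}
Suppose that $Y_{i-1}$ has been constructed. The fiber of $X_{i-1}\to Y_{i-1}$ is $(c+\ell-i+2)$-connective. So $X_{i-1}\to\Sigma Z_i\to\Sigma\tau_{\le c+\ell-i}Z_i$ extends over $Y_{i-1}$. Let $Y_i$ be the fiber of the extension.
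\end{proof}

\section{Proof of Theorem A (first part)}

The idea is that counterexamples in dimensions $2^b+j$, with $b\to\infty$, have a limit in a Tate spectrum. The limit is represented by a manifold of dimension $j+1$, to which the immersion theorem applies.

Let $B=BO$, let $\xi$ be the universal virtual bundle of rank $0$, and let $\eta=\xi\times\xi$, a virtual $G$-bundle over $B^2$. Suppose that $Z$ is a $G$-space over $B^2$, and put $Y=Z^{hG}$. Since $(B^2)^{hG}\simeq B$, the space $Y$ maps to $B$, and $\eta$ pulls back to $\xi+\xi\sigma$ over $Y\times BG$. The Tate diagonals \cite[III.1]{NS} of the fibers of $\xi$ assemble to give the first map in
\[
\gamma\colon Y^\xi\to(Y^{\xi+\xi\sigma})^{tG}\to(Z^\eta)^{tG}.
\]
Here the superscripts denote Thom spectra.

Call a space \emph{small} if it has finitely many components, its fundamental groups are finite $2$-groups, and its higher homotopy groups are finitely generated modules over the $2$-adic integers $\Z_2$. Call $Z$ \emph{tame} if there is a $G$-map $Z\to\hat Z$ such that
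\begin{itemize}
\item $\hat Z$ and $\hat Z^{hG}$ are small, and
\item the fibers are connected, with abelian uniquely $2$-divisible homotopy groups.
\end{itemize}
Such fibers are mod $2$ acyclic, and so are their homotopy fixed points. Hence $Z\to\hat Z$ and $Y\to\hat Z^{hG}$ are mod $2$ homology equivalences, and $H_*Z$ and $H_*Y$ have finite type.

\begin{thm}\label{segal}
If $Z$ is tame, then $\gamma$ is an equivalence after $2$-completion.
\end{thm}

The proof is deferred to \S4.

\begin{proof}[Proof of Theorem A]
Put $d=\alpha(j)$ if $j\not\equiv\alpha(j)\pmod4$, and $d=\alpha(j)-1$ otherwise. Put $k=j-d$. Since $j$ is even,
\begin{equation}\label{num}
d\ge1,\qquad k\not\equiv0\pmod 4,\qquad k\ge(j+1)-\alpha(j+1).
\end{equation}
We must show that for large $b$, every closed smooth manifold of dimension $n=2^b+j$ embeds in $\R^{2n-d}$. If not, then by \ref{hw} there are infinitely many $b$ for which some connected manifold $M_b$ of dimension $2^b+j$ has $\chi_{2n-d}\ne0$.

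\smallskip\noindent\emph{Step 1: periodicity.}
For a $0$-connective $G$-spectrum $X$ and $i\ge0$, set
\[
\Omega_i(X)=\pi_j(X\wedge S^{(j-i)\sigma})_{hG}.
\]
Multiplication by $a$ maps $\Omega_{i+1}$ to $\Omega_i$. The functor $\Omega_i$ vanishes on $(i+1)$-connective spectra. So by \ref{twoa},
\begin{equation}\label{exp}
\text{the image of }\Omega_{2i+1}(X)\to\Omega_i(X)\text{ is killed by }2^{i+1}.
\end{equation}

Map $M_b$ to $B$ by its stable normal bundle. Let $Q_b$ be the cofiber of $\Delta^\eta\to(M_b^2)^\eta$. We have $\D=S^{\eta-n-n\sigma}$. Homotopy orbits and homotopy fixed points agree for finite free $G$-spectra. So \eqref{pd} and \eqref{Om} give
\[
\pi_0O_{2n-i}\cong\pi_n(Q_b\wedge S^{(n-i)\sigma})_{hG}.
\]
For $i<b$, both this group and $\Omega_i(Q_b)$ can be computed over the skeleton $\R P^b\subset BG$. Over this skeleton $2^b\sigma$ is stably trivial. A trivialization identifies the two groups, compatibly with $a$. Thus the classes $\chi_{2n-i}$ give compatible elements
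\[
\omega_{b,i}\in\Omega_i(Q_b),\qquad i<b .
\]
For $b>d$, the element $\omega_{b,d}$ is nonzero, and its order is a power of $2$.

\smallskip\noindent\emph{Step 2: a universal example.}
Let $\mathbb I$ be the Brown--Comenetz spectrum representing $\Hom(\pi_0(-),\Z/2^\infty)$, with trivial action. Let $E=\Sigma^j\mathbb I\wedge S^{-k\sigma}$. Homotopy classes of $G$-maps $X\to E$ correspond to homomorphisms $\Omega_d(X)\to\Z/2^\infty$. The group $\pi_qE$ is zero for $q>d$ and is a finite $2$-group for $q<d$. The group $\pi_dE$ is $\Z/2^\infty$, on which $G$ acts by $(-1)^k$.

Let $Z\to B^2$ be the fiberwise infinite loop space of $S^{-\eta}\wedge E$. It does not depend on $b$. The fiber of $Y=Z^{hG}\to B$ is $\Omega^\infty E^{hG}$. The space $Z$ is tame: one obtains $\hat Z$ by $2$-completing $E$ and $B$. This replaces $\pi_dE$ by a copy of $\Z_2$ in degree $d+1\ge2$, and each $\Z$ in $\pi_*B$ by $\Z_2$.

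Choose a $G$-map $Q_b\to E$ which is nonzero on $\omega_{b,d}$. It is adjoint to a $G$-map of pairs $(M_b^2,\Delta)\to(Z,B^2)$ over $B^2$, where $B^2\subset Z$ is the zero section. Therefore it factors through $Z^\eta/(B^2)^\eta$, which is a summand of $Z^\eta$. We obtain a map $Q_b\to Z^\eta$ which is nonzero on $\omega_{b,d}$.

Since $H_*Z$ has finite type, only finitely many elements of $\Omega_i(Z^\eta)$ are killed by $2^{i+1}$. By \eqref{exp} and a diagonal argument, we may pass to a subsequence along which, for each $i$, the image of $\omega_{b,i}$ in $\Omega_i(Z^\eta)$ is eventually constant. This gives an element of $\lim_i\Omega_i(Z^\eta)$ with nonzero component at $i=d$. The group $\pi_{j+1}(Z^\eta)^{tG}$ surjects onto this limit. Hence the homomorphism
\[
\partial\colon\pi_{j+1}(Z^\eta)^{tG}\to\Omega_d(Z^\eta)
\]
induced by \eqref{tate} is nonzero.

\smallskip\noindent\emph{Step 3: bordism.}
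We show that $\partial\gamma_*=0$. An element of $\pi_{j+1}Y^\xi$ is represented by a closed smooth $(j+1)$-manifold $W\to Y$ with stable normal bundle $\xi$. In particular it comes from $W^\xi$. By Cohen's theorem and \eqref{num}, $\xi+k$ is represented over $W$ by a vector bundle $\nu$ of rank $k$.

The Tate diagonal of a suspension spectrum is induced by the diagonal of the space. So the fiberwise diagonal $S^\nu\to S^{\nu+\nu\sigma}$ lifts $W^\xi\to(W^{\xi+\xi\sigma})^{tG}$ to $(W^{\xi+\xi\sigma}\wedge S^{k\sigma})^{hG}$. By \eqref{tate} and naturality, $\partial\gamma_*$ kills the given element.

\smallskip\noindent\emph{Step 4: completion.}
We check that $\pi_jY^\xi$ is finitely generated. If $k$ is odd, the homotopy groups of $\Omega^\infty E^{hG}$ are finite, and the assertion is clear.

Otherwise $k\equiv2\pmod4$ and $d$ is even. There is then a fibration $Y\to Y_0$ with fiber $K(\Z/2^\infty,d)$, where the fiber of $Y_0\to B$ has finite homotopy groups. As $d$ is even, the reduced integral homology of $K(\Z/2^\infty,d)$ is finite except in degree $d$. The homology of $Y_0$ with twisted $\Z/2^\infty$ coefficients is finite in degrees not divisible by $4$, because the rational homology of $BSO$ vanishes in those degrees. Since $j-d=k$, the Serre spectral sequence shows that $H_j(Y^\xi;\Z)$ is finitely generated. Each group $H_p(Y^\xi;\pi_q\SS)$ with $q>0$ is finite, so $\pi_jY^\xi$ is finitely generated as well.

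It follows that $\Hom(\Z/2^\infty,\pi_jY^\xi)=0$. By \ref{segal},
\[
\pi_{j+1}(Z^\eta)^{tG}\cong\Ext(\Z/2^\infty,\pi_{j+1}Y^\xi),
\]
so $\gamma_*$ is onto modulo every power of $2$. By \eqref{exp}, $2^{d+1}\partial=0$. Step 3 now gives $\partial=0$, contradicting Step 2.
\end{proof}

\section{Theorem A: completion of the proof}

It remains to prove \ref{segal}. Write $H_G^*$ for Borel cohomology. A map of $\A$-modules is a \emph{Tor-equivalence} if it induces an isomorphism on $\Tor^\A_*(\F,-)$. We use the following results.

\begin{enumerate}
\item[(a)] For a bounded below spectrum $X$ of finite type, $\Si(X)=H_G^*(X\wedge X)[x^{-1}]$ is the desuspended Singer construction on $H^*X$. The Tate diagonal induces a map $\Si(X)\to H^*X$ of degree one, which is a Tor-equivalence \cite{AGM}, \cite{LR}. If $H^*X$ is $\A$-free, then $\Si(X)$ is free over each of the finite subalgebras $\A(h)$ \cite[\S2]{AGM}.

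\item[(b)] Let $\Fix$ be the left adjoint of $\F[x]\otimes-$, from unstable $\F[x]$-$\A$-modules to unstable modules. It is exact and takes tensor products over $\F[x]$ to tensor products. Moreover $\Fix(\F[x]\otimes L)=TL$, where $T$ is Lannes's functor \cite[\S4]{La}.

\item[(c)] If $Z$ and $Z^{hG}$ are small, then $\Fix H_G^*Z\cong H^*Z^{hG}$ \cite[\S4]{La}, \cite{Mo}. The same therefore holds for tame $Z$.

\item[(d)] Every injective unstable module is a sum of retracts of modules $H^*BV\otimes L$, with $V$ an elementary abelian $2$-group and $L$ finite \cite{LS}.
\end{enumerate}

Let $\Lambda=H_G^*(B^2)$, so that $\Fix\Lambda=H^*B$. Let $N$ be an unstable $\Lambda$-$\A$-module. Write $N^\eta$ and $(\Fix N)^\xi$ for the modules with Steenrod action twisted by the Thom classes. Define
\[
\epsilon_N\colon N^\eta[x^{-1}]\to(\Fix N)^\xi
\]
as follows: apply the unit $N\to\F[x]\otimes\Fix N$, multiply by the Euler class $\sum_iw_i(\xi)x^{-i}$ of $\xi\sigma$, and take the coefficient of $x^{-1}$. Each of the three steps is $\A$-linear.

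For $N=H_G^*Z$, this is the map induced by $\gamma$ on the colimit of the cohomology of the tower in \eqref{tate}. A tower of bounded below spectra with mod $2$ homology of finite type has an inverse limit Adams spectral sequence. It starts from $\Ext_\A$ of this colimit and converges strongly to the homotopy of the $2$-completed limit \cite[\S2]{LR}. So \ref{segal} follows from the next statement.

\begin{claim}
$\epsilon_N$ is a Tor-equivalence for every $N$.
\end{claim}

\begin{proof}
The source and target are exact functors of $N$. By the bar resolution, it is enough to treat $N=\Lambda\otimes L$ with $L$ unstable. By (b), the map then has the form
\[
\Si(MO)\otimes L\to H^*MO\otimes TL .
\]
Since $H^*MO$ is $\A$-free, both sides are free over every $\A(h)$. So their higher Tor groups vanish, and their groups $\Tor_0$ are exact functors of $L$ which preserve sums. By (d), and by filtering the finite factors by degree, we are reduced to $L=H^*BV=\F[y_1,\dots,y_s]$.

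Let $v\in V$ act on $N$ by $y_i\mapsto y_i+y_i(v)x$. On $TL=H^*BV\otimes\F^V$ this induces translation of $V$. So the target of $\epsilon_N$ is a free $\F[V]$-module with invariants $H^*(MO\wedge BV_+)$.

The invariants of $\F[x^{\pm1}]\otimes L$ form the ring $\F[x^{\pm1}][y_i^2+xy_i]=\Si(BV_+)$. The translates of $y_1\cdots y_s$ are a basis of $\F[x^{\pm1}]\otimes L$ over this ring. So the source of $\epsilon_N$ is a free $\F[V]$-module with invariants $\Si(MO\wedge BV_+)$. On invariants, $\epsilon_N$ is the map in (a).

Filter both sides by powers of the augmentation ideal of $\F[V]$. By freeness, the map on each quotient is a finite sum of copies of the map on invariants. The five lemma completes the proof.
\end{proof}

\section{Proof of Theorem B and Corollary C}

We assume Theorem D in this section.

\begin{proof}[Proof of Theorem B]
Let $m=2n-d$ and $r=\beta(n)-d-1$. The hypothesis says that $2(r-1)>d$. By Theorem D, $\chi_{m-1}$ comes from a class of filtration $\ge r-1$ in $\pi_0(\bar H\wedge O_{m-1})$. By \ref{twoa} and \ref{basic}, the composite
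\[
\bar H\wedge O_{m-1}\to O_{m-1}\xrightarrow{a}O_m\to H\Z\wedge O_m
\]
is null. So $\chi_m$ comes from a class $z$ of filtration $\ge r-1$ in $\pi_0X$, where $X=\tau_{>0}\SS\wedge O_m$.

Adams's vanishing theorem \cite[Thm.~2.1]{Ad} says that if an $\A$-module $L$ is $\A(0)$-free and zero below degree $c$, then $\Ext_\A^{s,t}(L,\F)=0$ for $t<c+3s-2$. The $Sq^1$-homology of $\A/\A Sq^1$ is concentrated in degree zero, so $H^*(\tau_{>0}\SS)$ is $\A(0)$-free. Hence the theorem applies to $H^*X$ with $c=2-d$. It gives $\Ext_\A^{s,s}(H^*X,\F)=0$ for $2s>d$.

So $z$ has infinite Adams filtration in the finite group $\pi_0X$, and therefore has odd order. By \ref{basic}, $\chi_m=0$. Finally $n\ge2\beta(n)^2\ge2d+3$, so \ref{hw} applies.
\end{proof}

\begin{proof}[Proof of Corollary C]
(1) Let $2^{\lambda-1}\le n<2^\lambda$ and $c=\lceil3\log_2\lambda\rceil$. Suppose that the residue of $n$ modulo $2^c$ lies in $[2\lambda^2,2^c-2\lambda^2)$. This excludes a fraction $O(1/\lambda)$ of these $n$. Every $t$ with $|t-n|\le2\lambda^2$ then agrees with $n$ outside the last $c$ digits. So $\beta(n)\ge\alpha(n)-c$, and we apply Theorem B.

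(2) If $2^c$ divides $n$ and $|t-n|<2^c$, then $\alpha(t)\ge\alpha(n)$. So $\beta(n)=\alpha(n)$.
\end{proof}

\section{Weights of functors}

In this section, functors take values in finite dimensional $\F$-vector spaces. For functors $F,P$ on a small $\infty$-category, let $\Ext^i(F,P)$ be $\pi_{-i}$ of their mapping spectrum as functors to $H$-modules. It vanishes for $i<0$. By \cite[\S5]{GHN}, the mapping spectrum is the limit
\begin{equation}\label{end}
\lim_{K\to K'}H\!\Hom(F(K),P(K'))
\end{equation}
of Eilenberg--Mac\,Lane spectra over the twisted arrow category. Write $F\perp P$ if all the groups $\Ext^i(F,P)$ vanish. We need three formal facts.

\begin{enumerate}
\item[(i)] If $\lambda$ is left adjoint to $\rho$, then $\Ext^*(F,P\circ\lambda)\cong\Ext^*(F\circ\rho,P)$. In particular, $F\perp\F$ if $F$ is \emph{reduced}, that is, zero on a terminal object.
\item[(ii)] If $F_1\perp P_1$, then $F_1\boxtimes F_2\perp P_1\boxtimes P_2$ on the product category. This follows by computing \eqref{end} one variable at a time.
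\item[(iii)] If $F\perp P$ and $F\perp P\otimes P$, then $F\perp\Lambda^2P$. The same holds with the variables interchanged.
\end{enumerate}
To see (iii), use the exact sequences
\[
0\to\Lambda^2P\to(P\otimes P)^G\to P\to0,\qquad
0\to(P\otimes P)^G\to P\otimes P\to\Lambda^2P\to0 .
\]
They give $\Ext^i(F,\Lambda^2P)\cong\Ext^{i-1}(F,\Lambda^2P)$ for all $i\in\Z$. The argument in the other variable is the same.

Let $\C$ be the $\infty$-category of pointed connected CW complexes with finite skeleta. Regard the homology groups $H_t$ as functors on $\C$. Note that $H_0$ is constant.

\begin{defn}
A functor $P$ on $\C$ has \emph{weight $\le w$} if $H_s\otimes H_t\perp P$ whenever $\alpha(s)+\alpha(t)>w$.
\end{defn}

The condition passes to retracts. If it holds for two terms of a short exact sequence, it holds for the third.

\begin{lem}\label{tensor}
If $P$ and $P'$ have weights $\le w$ and $\le w'$, then $P\otimes P'$ has weight $\le w+w'$.
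\end{lem}

\begin{proof}
The diagonal $\C\to\C\times\C$ is left adjoint to the product. By (i) and the K\"unneth formula, $\Ext^*(H_s\otimes H_t,P\otimes P')$ is the sum of the groups
\[
\Ext^*\big((H_{s_1}\otimes H_{t_1})\boxtimes(H_{s_2}\otimes H_{t_2}),\,P\boxtimes P'\big)
\]
with $s_1+s_2=s$ and $t_1+t_2=t$. If $\alpha(s)+\alpha(t)>w+w'$, then $\alpha(s_1)+\alpha(t_1)>w$ or $\alpha(s_2)+\alpha(t_2)>w'$. Now apply (ii).
\end{proof}

\begin{lem}\label{key}
$H_q$ has weight $\le q$.
\end{lem}

\begin{proof}
The case $q=0$ follows from (i). For $q>0$, let $\V$ be the $\infty$-category of $H$-modules with finite homotopy groups concentrated in degrees $1,\dots,q$. The functor $K\mapsto\tau_{\le q}(H\wedge K)$ from $\C$ to $\V$ is left adjoint to $\Omega^\infty$. By (i), we must show that
\[
(H_s\otimes H_t)\circ\Omega^\infty\perp\pi_q\qquad\text{if }\alpha(s)+\alpha(t)>q .
\]

If $F_1$ and $F_2$ are reduced functors on $\V$, then $F_1\otimes F_2\perp\pi_q$. This is Pirashvili's lemma. Indeed, direct sum is left adjoint to the diagonal, and $\pi_q\circ\oplus=(\pi_q\boxtimes\F)\oplus(\F\boxtimes\pi_q)$, so (i) and (ii) apply. This settles the case $s,t>0$, and we may assume $s=0$.

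By Serre \cite{Se}, $H^*K(\F,c)$ is polynomial on the classes $Sq^I\iota$ with $I$ admissible of excess $e<c$. One can write $|I|=\sum r_i(2^i-1)$ with $\sum r_i=e$, so the degree $c+|I|$ is a sum of $c$ powers of two. Hence, for $V\in\V$, the algebra $H^*(\Omega^\infty V)$ is polynomial, and its space of indecomposables $I^u(V)$ in degree $u$ is zero unless $\alpha(u)\le q$.

The powers of the augmentation ideal give a finite natural filtration of $H^t\circ\Omega^\infty$. Its quotients are sums of functors
\[
\bigotimes_u\Sym^{i_u}(I^u),\qquad\sum_u u\,i_u=t .
\]
If two of the $i_u$ are nonzero, this is a tensor product of reduced functors. Otherwise it is $\Sym^i(I^u)$ with $ui=t$, and $i$ is not a power of two because $\alpha(t)>q$. Choose $0<h<i$ with $\binom ih$ odd. Then $\Sym^i$ is a retract of $\Sym^h\otimes\Sym^{i-h}$. In both cases, Pirashvili's lemma applies to the dual functor.
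\end{proof}

Call a graded functor \emph{light} if its part of degree $q$ has weight $\le q$ for every $q\ge0$, and it is zero in negative degrees. Tensor powers of $H_*$ are light. If $U$ is light, then by (iii) so are $(U\otimes U)^G$ and the quotient $\Lambda^2U=(U\otimes U)/(U\otimes U)^G$.

\section{Proof of Theorem D (first part)}

For a system $\E$, let $R\E=p^*(H\wedge p_!\E)$, and let $J\E$ be the fiber of the unit $\E\to R\E$. By the triangle identity, the map
\begin{equation}\label{split}
H\wedge p_!\E\to H\wedge p_!R\E
\end{equation}
has a natural equivariant retraction. Theorem D is a consequence of the following statement about complexes.

\begin{thm}\label{cx}
Let $d,r\ge1$ with $d+r\le\beta(n)$, and let $m=2n-d$. If $K$ is a connected finite simplicial complex of dimension $\le n$, then $a^m\colon\Q_K\to\Q_K\wedge S^{m\sigma}$ lifts to $J^r\Q_K\wedge S^{m\sigma}$.
\end{thm}

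\begin{proof}[Proof of Theorem D]
The mod $2$ Thom isomorphism for $\D$ over $M^2_{hG}$, together with \eqref{pd}, gives a natural equivalence of $G$-spectra
\[
H\wedge p_*\E\simeq\Sigma^{-2n}H\wedge p_!\E .
\]
By \eqref{split}, the map $H\wedge p_*J\E\to H\wedge p_*\E$ is equivariantly null. So $p_*J\E\to p_*\E$ lifts to $\bar H\wedge p_*\E$. By iteration, $p_*J^r\Q_M\to p_*\Q_M$ lifts to $\bar H^{\wedge r}\wedge p_*\Q_M$. By \ref{cx}, \eqref{Om} and \ref{basic}, the class $\chi_m$ lifts to $\bar H^{\wedge r}\wedge O_m$.
\end{proof}

\section{Theorem D: completion of the proof}

We now prove \ref{cx}. The map $a^m$ is natural in $K$, and we exploit this by letting $K$ vary over all of $\C$. Put $k=d+r$, so that $n\ge2k^2$ and
\begin{equation}\label{window}
\alpha(t)\ge k\qquad\text{for }|t-n|\le2k^2 .
\end{equation}

A \emph{natural system} is a functor to spectra from the Grothendieck construction of $K\mapsto K^2_{hG}$ over $\C$. It consists of systems $\E_K$ and coherent maps $\E_K\to f^*\E_{K'}$ for $f\colon K\to K'$. The systems $\Q_K$ form a natural system $\Q$, and $R$ and $J$ act on natural systems.

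\subsection{A tower of coefficients}

\begin{lem}\label{coeff}
There is a tower of natural systems $\E_\ell\to\dots\to\E_0=0$ with $\ell\le\frac32k(k-1)$, and a map $\Q/J^r\Q\to\E_\ell$, such that
\begin{itemize}
\item the fiber of $\Q/J^r\Q\to\E_\ell$ is $(d+1)$-connective, and
\item each layer is a constant system $\Sigma^qHP(K)$, where $1\le q<k$ and $P$ is a functor of weight $\le k-1$.
\end{itemize}
\end{lem}

\begin{proof}
The tower $\{\Q/J^s\Q\}_{s\le r}$ has layers $RJ^s\Q$ for $0\le s<r$. Apply \ref{tower} with $c=d$. The new layers are $\tau_{\le k-1-s}RJ^s\Q$.

The homotopy of $RJ^s\Q_K$ is the graded $\F[G]$-module $A^s=H_*(p_!J^s\Q_K)$. Let $\bar C$ be the positive degree part of $H_*(K^2)\otimes\pi_*(H\wedge H)$. The splitting of \eqref{split} gives $\Sigma A^{s+1}\cong\bar C\otimes A^s$. Hence, naturally in $K$,
\[
A^s\cong\Sigma^{-s}\,\bar C^{\otimes s}\otimes A^0,\qquad
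A^0=(H_*K\otimes H_*K)/\Delta_*H_*K .
\]
In particular, $A^s$ is zero in degrees $\le0$.

The $G$-module $\bar C^{\otimes s}$ is a natural summand of $U\otimes U\otimes\pi_*(H\wedge H)^{\otimes s}$, where $U=(H_*K)^{\otimes s}$. So its invariants and the quotient by them are light, and $G$ acts trivially on both. The map $\Delta_*$ is injective. So the submodule $(H_*K\otimes H_*K)^G/\Delta_*H_*K$ of $A^0$ and the quotient $\Lambda^2H_*K$ are also light, with trivial action.

Tensor these two filtrations. By \ref{tensor}, the part $A^s_q$ of degree $q$ has a filtration with three quotients, each with trivial action and of weight $\le q+s$. Refine the tower first by the Postnikov towers of its layers, and then by these filtrations. Only degrees $1\le q\le k-1-s$ occur, which gives the stated bounds.
\end{proof}

Set $\mathcal F_i=\E_i\wedge S^{m\sigma}$. The layers of this tower are constant systems $\Sigma^{m+q}HP$.

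If $\dim K\le n$, then $K^2$ is obtained from $\Delta$ by attaching free $G$-cells of dimension $\le2n$. So every map from $\Q_K$ to a $(2n+1)$-connective system is null. It therefore suffices to show that, for such $K$, the natural map
\[
\theta\colon\Q\xrightarrow{a^m}\Q\wedge S^{m\sigma}\to\mathcal F_\ell
\]
is null at $K$.

\subsection{Truncation along the diagonal}
The $\Phi\mathcal F_i$ form a tower of functors on the Grothendieck construction of $K\mapsto K$ over $\C$. Apply \ref{tower} with $c=n+1$ to obtain $\Phi\mathcal F_\bullet\to\Psi_\bullet$. Let $\T$ be the twisted arrow category of $\C$. Define a tower of functors on $\T$ by
\[
\Theta_i(f\colon K\to K')=\fib\big(\Gamma(K^2_{hG};f^*\mathcal F_i)\to\Gamma(K;f^*\Psi_i)\big).
\]
By \eqref{rel}, there is a natural map
\begin{equation}\label{cmp}
\map(\Q_K,f^*\mathcal F_\ell)\to\Theta_\ell(f).
\end{equation}
Its cofiber is the spectrum of sections over $K$ of an $(n+2)$-connective fiberwise spectrum. So \eqref{cmp} is injective on $\pi_0$ when $\dim K\le n$.

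Since $\theta$ is a map of natural systems, it gives a point in the limit over $\T$ of the source of \eqref{cmp}. We obtain a class $[\theta]\in\pi_0\lim_\T\Theta_\ell$. Let $Z_i$ be the fiber of $\Theta_i\to\Theta_{i-1}$.

\begin{claim}
$\pi_0\lim_\T\tau_{\le\ell-i}Z_i=0$ for $1\le i\le\ell$.
\end{claim}

Granting the claim, apply \ref{tower} to $\Theta_\bullet$ with $c=0$. The resulting map $\Theta_\ell\to Y_\ell$ is objectwise injective on $\pi_0$, and $\pi_0\lim_\T Y_\ell=0$. So $[\theta]$ vanishes at every object of $\T$. Evaluating at the identity map of $K$ proves \ref{cx}.

\subsection{Proof of the claim}
Let $\Sigma^{m+q}HP$ be the $i$th layer of $\mathcal F_\bullet$, and put $c=n+1+\ell-i$. Then $c\le m$, because $\ell+d\le2k^2\le n$. The spectrum $Z_i(K\to K')$ is the tensor product of $P(K')$ with the fiber of
\[
\Sigma^{m+q}C^*(K^2_{hG})\to C^*(K)\otimes\tau_{\le c}\Sigma^{m+q}C^*(BG),
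\]
where $C^*$ denotes mod $2$ cochains. On $\pi_h$ this is a map
\[
\rho_h\colon H_G^e(K^2)\to\bigoplus_{t\le v}H^t(K)\,x^{e-t},\qquad e=m+q-h,\quad v=c-h .
\]
It restricts to the diagonal and discards the terms with $t>v$.

We recall Steenrod's description of $H_G^e(K^2)$. The image of the transfer is naturally isomorphic to $(\Lambda^2H^*K)^e$, and it restricts to zero on the diagonal. The quotient is $\bigoplus_{t\le u}H^t(K)$, where $u=\lfloor e/2\rfloor$. Here $z\in H^t(K)$ corresponds to $x^{e-2t}$ times the external square of $z$. This class restricts on the diagonal to $\sum_sSq^sz\,x^{e-t-s}$.

The total square is unitriangular with respect to degree. So $\ker\rho_h$ and $\operatorname{coker}\rho_h$ have finite natural filtrations with quotients among the functors
\begin{equation}\label{list}
\begin{gathered}
H^t\quad(t\text{ between }u\text{ and }v),\\
H^s\otimes H^t\quad(s+t=e),\qquad \Lambda^2H^{e/2}\quad(e\text{ even}).
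\end{gathered}
\end{equation}

Suppose that $0\le h\le\ell-i+1$. Then $n\le v\le n+\ell$ and $|u-n|\le\ell+k\le 2k^2$. By \eqref{window}, $\alpha(t)\ge k$ for all $t$ between $u$ and $v$ inclusive. Also $\alpha(e)\ge\alpha(u)\ge k$. Since $P$ has weight $\le k-1$, the dual $F$ of each functor in \eqref{list} satisfies $F\perp P$. For the exterior square, this uses fact (iii) of \S6.

For $0\le h\le\ell-i$, the functor $\pi_hZ_i$ is an extension of $\ker\rho_h\otimes P$ by $\operatorname{coker}\rho_{h+1}\otimes P$. By \eqref{end}, the limit over $\T$ of its Eilenberg--Mac\,Lane spectrum is zero. Hence
\[
\lim_\T\tau_{\le\ell-i}Z_i\simeq\lim_\T\tau_{<0}Z_i ,
\]
and the right hand side has no homotopy in degree zero. This proves the claim, and with it Theorem D. \qed

\end{document}
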